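# Deconfinement in non-abelian lattice gauge theory in five and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Wilson's lattice gauge theory obeys the perimeter law at weak coupling in every dimension $d\ge5$, for every compact matrix group. In particular, $SU(N)$ and $U(N)$ lattice Yang–Mills theories have a zero-temperature deconfinement transition in these dimensions. For $U(N)$ the weak coupling phase is also massless. In dimension four, the same method shows that the string tension vanishes faster than every power of the coupling. The main tool is an infrared bound for nonlinear gauge-invariant observables.

## 1. Introduction

Let $G$ be a closed subgroup of $U(N)$ and let $d\ge3$. A configuration assigns $U(x,y)=U(y,x)^*\in G$ to each oriented edge of $\mathbb Z^d$. The holonomy of a path is the ordered product of these matrices along it. Wilson's theory weights product Haar measure by
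$$\prod_p\exp\bigl(-\beta\operatorname{Re}\operatorname{tr}(I-U_p)\bigr),$$
where $U_p$ is the holonomy of the plaquette $p$.

Throughout, $\mu$ is any translation-invariant Gibbs measure for this weight, for example any limit of periodic boxes. Let $W(R,T)$ be the expectation of $N^{-1}\operatorname{Re}\operatorname{tr}$ of the holonomy of an $R\times T$ rectangle. The string tension is $\sigma=\limsup_{R\to\infty}-R^{-2}\log W(R,R)$.

The basic question at weak coupling (large $\beta$) is whether static charges are confined. For $SU(N)$, four is predicted to be the critical dimension:

- for $d=3$, $\sigma$ should be of order $\beta^{-2}$;
- for $d=4$, $\sigma$ should be positive but exponentially small in $\beta$;
- for $d\ge5$, confinement should fail.

The last prediction goes back at least to Creutz's simulations of 1979 [9]; see also [10].

### Previous results

For $SU(N)$ with $N\ge2$ and for $U(N)$, Osterwalder and Seiler [18] proved that $\sigma>0$ at small $\beta$. Simon and Yaffe [22] proved that $W$ decays at least exponentially in the perimeter at every $\beta$.

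A perimeter lower bound at large $\beta$ is known for finite groups, by contour expansions (see [21]). For $U(1)$ in $d\ge4$ it is the theorem of Guth [15] and Fröhlich and Spencer [13], which uses abelian duality.

For continuous non-abelian groups, Borgs and Seiler [5] proved deconfinement at positive temperature. There one direction has a fixed finite period, and $\beta$ is large depending on that period. Kovács and Tomboulis [17] obtained a perimeter law for $SU(2)$ after constraining the measure.

For Wilson's $SU(N)$ or $U(N)$ theory on $\mathbb Z^d$, with $N\ge2$ and $d\ge5$, the best lower bound I know of is Seiler's area bound $W(R,T)\ge W(1,1)^{RT}$ [20]. For $U(N)$, Chatterjee's formula for the leading term of the free energy [7] and convexity then give $\sigma\le C/\beta$.

In dimensions three and four, Bałaban [4] proved ultraviolet stability. OpenAI has recently announced a construction of a four-dimensional continuum limit that builds on his work (see [6]). I have not been able to compare that construction with the case $d=4$ of Theorem 3 below, and it may give more there. Theorems 1 and 2 concern a different regime: arbitrarily large distances at fixed coupling in $d\ge5$.

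### New results

All constants $\beta_0,C,c$ are positive and depend only on $N$ and $d$.

**Theorem 1 (perimeter law).** *Let $d\ge5$ and $\beta\ge\beta_0$. For every closed $G\subseteq U(N)$, every translation-invariant Gibbs measure and all $R,T\ge1$,*
$$W(R,T)\ \ge\ \tfrac12\,e^{-C(R+T)/\beta}.$$

Together with [18], this proves a deconfinement transition for $SU(N)$, $N\ge2$, and for $U(N)$ in every dimension $d\ge5$. Chatterjee [8] showed that exponential decay of correlations under arbitrary boundary conditions implies unbroken centre symmetry, and that the latter implies confinement. Both properties therefore fail for these groups when $\beta\ge\beta_0$.

**Theorem 2 (no mass gap).** *In the setting of Theorem 1, suppose that $G$ contains all scalars $e^{it}I$, as $U(N)$ does. For every $m>0$ there is a real gauge-invariant local function $f$ with $\operatorname{Var}f>0$ such that*
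$$\operatorname{Cov}(f,\tau_{te_0}f)\ge e^{-mt}\operatorname{Var}f\qquad\text{for all integers }t\ge0 .$$
*Here $\tau_{te_0}$ is translation by $t$ along a coordinate axis.*

**Theorem 3 (dimensions three and four).** *For $\beta\ge\beta_0$, every $G$ and every $\mu$,*
$$\sigma\le \exp(-c\beta^{1/6})\quad\text{if }d=4,\qquad\qquad \sigma\le\beta^{-2}\exp\bigl(C\sqrt{\log\beta}\bigr)\quad\text{if }d=3 .$$

The power $\beta^{-2}$ is the predicted one. The exponent $1/6$ falls short of the predicted value $1$. I also do not prove masslessness for $SU(N)$.

### Method

We construct a smeared parallel transport between two distant points of a time slice. It is nearly unitary, and its Lipschitz constant does not grow with the distance. It therefore defines a state of two static charges with bounded energy. This variational idea resembles Zwanziger's Coulomb gauge bound [24].

Two estimates drive the construction. The first says that Lipschitz gauge-invariant functions of a slice are concentrated (Theorem 4.3). It is a nonlinear version of the infrared bound of Fröhlich, Simon and Spencer [12], and a lattice relative of the cluster estimate of Araki, Hepp and Ruelle [3]. The second says that if the distance between a parallel transport and its mirror image is concentrated, then it is small (Lemma 4.4).

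Together they let us synchronize gauges on larger and larger cubes, in the spirit of [1, 23]. We use reflection positivity [11, 18], including in diagonal hyperplanes. Diagonal reflections were used for gauge theories in [16] and for spin systems in [2, 19].

## 2. Notation

Put $D=d-1$ and use coordinates $x_0,\dots,x_D$. We call $x_0$ time, and $\{x_0=0\}=\mathbb Z^D$ the *slice*.

For linear maps, $|A|$ is the Hilbert–Schmidt norm and $\langle A,B\rangle=\operatorname{Re}\operatorname{tr}AB^*$. A *contraction* has operator norm at most $1$. The distance between two products of contractions is at most the sum of the distances between corresponding factors. Let $\Pi$ replace each singular value $s$ of a map by $\min(s,1)$. This is the nearest-point projection onto the convex set of contractions. So it is $1$-Lipschitz and commutes with multiplication by unitaries.

Let $k(u,v)=e^{-\beta|u-v|^2/2}$. If a plaquette is split into two paths with the same endpoints and holonomies $u,v$, its weight is $k(u,v)$. For a finite set $E$ of edges, put $k_E(u,v)=\prod_{e\in E}k(u(e),v(e))$. Gaussian kernels are strictly positive definite, so:

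**(G)** If $\nu$ is a finite signed measure on a compact subset $S$ of a Euclidean space, and $\int k(u,a)\,\nu(du)=0$ for all $a\in S$, then $\nu=0$.

A *local* function is a continuous function of finitely many edges. A lattice symmetry $\theta$ acts by $(\theta F)(U)=F(U\circ\theta)$, and $\tau_x$ is translation by $x$. A *mirror* is a hyperplane $x_i=r$ or $x_i\pm x_j=r$, with $r\in\mathbb Z$. Its two sides are the closed half-spaces.

Gauge transformations are the maps $U(x,y)\mapsto h_xU(x,y)h_y^*$ with $h_x\in G$. A *transporter* from $x$ to $y$ is a function with values in $N\times N$ contractions that transforms as $M\mapsto h_xMh_y^*$.

For $x$ in the slice, let $g_t(x)$ be the straight holonomy from $x$ to $x+te_0$. The configuration in temporal gauge is
$$X_t(x,y)=g_t(x)\,U(x+te_0,y+te_0)\,g_t(y)^* .$$
A gauge transformation acts on all the $X_t$ through its restriction to the slice. Every Gibbs measure is gauge invariant. Hence the measure and the law of $X=(X_t)_{t\in\mathbb Z}$ are both determined by expectations of gauge-invariant functions. In particular, one is invariant under a time translation or time reflection exactly when the other is.

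Conditioning on the temporal edges shows that $X$ satisfies the Gibbs equations for the weight
$$\prod_t w(X_t)\prod_{t,e}k\bigl(X_t(e),X_{t+1}(e)\bigr),\tag{2.1}$$
where $w$ is the product of the plaquette weights in the slice.

## 3. Reflection positivity

We need positivity in axial and diagonal mirrors at once. The usual torus argument does not give this, because different mirrors need different tori. We show that it holds for every translation-invariant Gibbs measure.

Fix a period $m$ and a real local function $\Phi$. Multiply the Wilson weight by $\exp\sum_{x\in m\mathbb Z^d}\tau_x\Phi$. Let $Z_n(\Phi)$ be the resulting partition function on $\{0,\dots,nm\}^d$ with free boundary, and let $p(\Phi)=\lim n^{-d}\log Z_n(\Phi)$. If $\nu$ is an $m\mathbb Z^d$-invariant Gibbs measure for the weight perturbed by $\Psi$, then
$$\nu(\Phi)\le p(\Psi+\Phi)-p(\Psi).\tag{3.1}$$
This standard fact follows from Jensen's inequality, since boundary conditions change $\log Z_n$ by $O(n^{d-1})$. We also use that $\mu$ is a mixture of ergodic translation-invariant Gibbs measures. See [14, Chapters 14–16].

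**Lemma 3.1.** *A Gibbs measure $\nu$ that is invariant under some $m\mathbb Z^d$ is invariant under $x_0\mapsto1-x_0$, and under $2\mathbb Z^d$.*

*Proof.* It suffices to prove the first claim. Applying it to translates and coordinate permutations of $\nu$, and composing reflections, gives the second.

*Step 1: $(X_0,X_1)$ and $(X_1,X_0)$ have the same law.* Write $k_E(u,v)=(k_u,k_v)$, where the $k_u$ are unit vectors in a tensor product of real Hilbert spaces, one for each edge. Fix $a,b\in G^E$. Define an antisymmetric operator $A$ of norm at most $2$ by
$$(k_u,Ak_v)=\int\bigl[k_E(u,a^h)k_E(v,b^h)-k_E(u,b^h)k_E(v,a^h)\bigr]\,dh,$$
where we average over gauge transformations $h$. Then $\Phi=(k_{X_0},Ak_{X_1})/k_E(X_0,X_1)$ is local and gauge invariant. Replace $m$ by a multiple, so that the $m\mathbb Z^D$-translates of $E$ are disjoint.

Let $s$ be small and $L=nm$. In temporal gauge,
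$$Z_n(\log(1+s\Phi))=(\psi,\,B_0\mathcal TB_1\mathcal T\cdots\mathcal TB_{L-1}\psi).$$
Here $\mathcal T=\int w(u)\,k_u\otimes k_u\,du\ge0$ and $\psi=\int w(u)k_u\,du$, with $u$ ranging over configurations on one slice of the box. Each $B_t$ is a tensor product of identities and copies of $1+sA$. There are $(1+o(1))n^d$ copies in all.

By antisymmetry, $\|1+sA\|\le(1+4s^2)^{1/2}\le e^{2s^2}$. Also $\|\psi\|\le1$ and $\|\mathcal T\|^{L-1}\le\operatorname{Tr}\mathcal T^{L-1}$. Since $k\le1$, this trace is at most the unperturbed free partition function with $L-1$ slices. So (3.1) gives $\nu(\log(1+s\Phi))\le2s^2$ for both signs of $s$. Hence $\nu(\Phi)=0$.

By gauge invariance we may drop the average over $h$ in this identity. Apply (G) on $G^E\times G^E$. It shows that the law of $(X_0|_E,X_1|_E)$, divided by $k_E$, is symmetric. So is the law itself.

*Step 2: two slices determine the law.* Suppose two Gibbs measures for (2.1) agree on $(X_r,\dots,X_t)$, where $r<t$. For $h\in G^E$, let $X^{(h)}$ be obtained by replacing $X_t(e)$ with $X_t(e)h(e)$ for $e\in E$. For $F$ depending on $X_r,\dots,X_t$, the Gibbs equations give
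$$\mathbb E F(X)=\mathbb E\Bigl[F(X^{(h)})\,q_h(X_{t-1},X_t)\,\frac{k_E(X_th,X_{t+1})}{k_E(X_t,X_{t+1})}\Bigr],$$
where $q_h>0$ is local and is the same for both measures.

As $F$ is arbitrary, the conditional expectation of the last fraction given $X_r,\dots,X_t$ is the same for both measures. By continuity, this holds almost surely for all $h$ at once. By (G), the conditional laws of $X_{t+1}|_E$ agree. The same argument works backwards in time, so the two measures coincide.

Apply this to the laws of $(X_t)$ and $(X_{1-t})$, which agree on two slices by Step 1. ∎

**Proposition 3.2.** *Let $\mu$ be a translation-invariant Gibbs measure.*

*(a) Let $\theta$ be the reflection in a mirror. Then $\mu$ is $\theta$-invariant, and $\mu(F\,\theta F)\ge0$ for every bounded real $F$ supported on one side.*

*(b) For every real local $F$ and every finite $E$,*
$$\mathbb E\bigl[F(X_0,X_{-1},\dots)\,F(X_1,X_2,\dots)\big/k_E(X_0,X_1)\bigr]\ge0 .$$

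*Proof.* By symmetry, we may take $\theta$ to be the reflection in $\{l=0\}$, where $l=x_0$ or $l=x_0-x_1$ in (a), and $l=x_0-\frac12$ in (b). In (a), first take $F$ local and put $\Phi=F\,\theta F$. In (b), let $\Phi$ be the average of the integrand over gauge transformations. In each case $\theta\Phi=\Phi$.

Choose $v\in2\mathbb Z^d$ and $m$ so that $\tau_v\Phi$ is supported in $\{1\le l\le m-1\}$. Put $\Psi=\tau_v\Phi+\theta\tau_v\Phi$. This is a sum of two translates of $\Phi$ by vectors in $2\mathbb Z^d$.

Consider the weight perturbed by $-s\Psi$, with $s>0$, on the torus $\mathbb Z^d/2nm\Gamma$ for large $n$. In the diagonal case $\Gamma$ is generated by $e_0\pm e_1,e_2,\dots,e_D$. Otherwise $\Gamma=\mathbb Z^d$. Two fixed hyperplanes of $\theta$ cut this torus into halves, and each term of the perturbation lies in one half. In case (b), use gauge invariance to set the edges crossing these hyperplanes equal to $I$. The density then has the form
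$$H\cdot\theta H\cdot\prod_{p\text{ cut}}k(u_p,\theta u_p),$$
where $H$ and the $u_p$ depend on one half. Condition on the edges inside the hyperplanes. Since $k$ is positive definite, $\Phi$ has nonnegative expectation. In (b), the division by $k_E$ only removes some of the factors $k$.

Let $n\to\infty$ along a subsequence. We obtain a periodic Gibbs measure $\nu_s$ for the perturbed weight, with $\nu_s(\Phi)\ge0$. Two applications of (3.1) give $\nu_s(\Psi)\le\mu(\Psi)$. Any limit point $\nu$ as $s\downarrow0$ is a periodic Gibbs measure for the Wilson weight. By Lemma 3.1 it is $2\mathbb Z^d$-invariant. Therefore
$$2\mu(\Phi)=\mu(\Psi)\ge\nu(\Psi)=2\nu(\Phi)\ge0 .$$

To prove $\theta$-invariance, we may assume that $\mu$ is ergodic. Given a real local $F$, let $F_n$ be its average over a cube of $n^d$ translations, placed so that $F_n$ lies on one side. Apply positivity to $a+F_n$ and let $n\to\infty$. The mean ergodic theorem gives $(a+\mu(F))(a+\mu(\theta F))\ge0$ for all real $a$. Hence $\mu(F)=\mu(\theta F)$. Positivity extends to bounded $F$ by approximation in $L^2$. ∎

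We now use the standard Osterwalder–Schrader construction [11, 21]. Positivity in $\{x_0=0\}$ defines a Hilbert space of functions of $(X_t)_{t\ge0}$. On it, time translation is a self-adjoint contraction that commutes with the unitary space translations. It is nonnegative by (b) with $E=\emptyset$. So each real local function $f$ of the slice has a positive spectral measure $\rho_f$ on $[0,1]\times(-\pi,\pi]^D$ with
$$\mathbb E\bigl[f(X_0)\,(\tau_xf)(X_t)\bigr]=\int\lambda^te^{i\omega\cdot x}\,d\rho_f(\lambda,\omega),\qquad t\ge0.\tag{3.2}$$

Apply this to the entries of a straight holonomy. It shows that $T\mapsto W(R,T)=W(T,R)$ is the moment sequence of a probability measure on $[0,1]$. Thus $W$ is nonincreasing in each variable, and $W(nR,nR)\ge W(R,R)^{n^2}$ by Jensen's inequality. In particular,
$$\sigma\le-R^{-2}\log W(R,R)\qquad\text{for every }R.\tag{3.3}$$

## 4. A nonlinear infrared bound

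Give the edges of the slice independent complex $N\times N$ matrices $\xi(e)$, independent of $U$, with density proportional to $e^{-\beta|\xi|^2/2}$. Reversing an edge takes the adjoint. Put
$$Y=X_0+\xi .$$

An *observable* is a Lipschitz function $f$ of finitely many complex matrices $y(e)$, with $e$ in the slice. Its Lipschitz constant for the Euclidean norm is $\operatorname{Lip}f$. We write $\mathbb Ef$, $\|f\|_2$ and $\operatorname{sd}f$ for the mean, $L^2$ norm and standard deviation of $f(Y)$.

Let $\bar f(u)=\mathbb Ef(u+\xi)$. It transforms under gauge transformations as $f$ does. For real $f$, the Gaussian Poincaré inequality says
$$\mathbb E\bigl(f(u+\xi)-\bar f(u)\bigr)^2\le(\operatorname{Lip}f)^2/\beta.\tag{4.1}$$

The noise is introduced to make the next lemma true.

**Lemma 4.1.** *For every real observable $f$,*
$$\mathbb E\bigl(\bar f(X_0)-\bar f(X_1)\bigr)^2\le(\operatorname{Lip}f)^2/\beta .$$

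*Proof.* Restrict all variables to the finite support $E$ of $f$, and put $S=X_0+X_1+\xi$. By the parallelogram law, the conditional density of $S$ at $s$ is a constant times
$$e^{-\beta|s/2-X_0|^2}\,e^{-\beta|s/2-X_1|^2}\big/k_E(X_0,X_1).$$
Let $g(u,s)=\bar f(u)-f(s-u)$. Apply Proposition 3.2(b) for each $s$ and integrate. This gives $\mathbb E[g(X_0,S)g(X_1,S)]\ge0$.

Put $\Delta=\bar f(X_0)-\bar f(X_1)$ and $\eta_t=f(X_t+\xi)-\bar f(X_t)$. Then $g(X_0,S)=\Delta-\eta_1$ and $g(X_1,S)=-\Delta-\eta_0$. Each $\eta_t$ has mean zero given $X$. Hence $\mathbb E\Delta^2\le\mathbb E\eta_0\eta_1$, and (4.1) finishes the proof. ∎

Next we show that energy dominates momentum.

**Lemma 4.2.** *If $f$ is a real gauge-invariant local function of the slice, then $1-\lambda\ge|\omega|_\infty/6\pi$ for $\rho_f$-almost every $(\lambda,\omega)$.*

*Proof.* It suffices to treat $\omega_1$. Put $\zeta=\lambda e^{i\omega_1}$, $u=e_0+e_1$ and $v=e_0-e_1$. Choose an integer $r\ge1$ such that $f$ is supported in $|x_1|\le r$.

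Let $\theta$ be the reflection in $x_0+x_1=r$. Consider the Hilbert space of functions on $\{x_0+x_1\ge r\}$ with inner product $(F,F')=\mu(\overline{\theta F}\,F')$. The translations $\tau_{e_0}$ and $\tau_{e_1}$ induce mutually adjoint contractions on it. So $\tau_u$ induces an operator $S$ with $0\le S\le1$.

By gauge invariance, $f(X_t)=\tau_{te_0}f$. So for integers $a,b\ge0$,
$$\int\zeta^{a+r}\bar\zeta^{\,b}\,d\rho_f=\mu\bigl(f\,\tau_{(a+r)u+bv}f\bigr)=\bigl(\theta f,\ S^a\,\tau_{ru+bv}f\bigr).$$
Hence every polynomial $P$ satisfies
$$\Bigl|\int P(\zeta)\,\zeta^r\bar\zeta^{\,b}\,d\rho_f\Bigr|\le\|f\|_\infty^2\max_{[0,1]}|P| .$$

Take $P(z)=[z^m(1-z^m)]^n$. Its maximum on $[0,1]$ is $4^{-n}$, and the absolute values of its coefficients sum to $2^n$. Expanding $\overline{P(\zeta)\zeta^r}$ in powers of $\bar\zeta$ gives
$$\int|\zeta^m(1-\zeta^m)|^{2n}\lambda^{2r}\,d\rho_f\le2^{-n}\|f\|_\infty^2 .$$
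Let $n\to\infty$. Almost everywhere, $\lambda^{2m}|1-\zeta^m|^2\le\frac12$ for all $m\ge1$.

If $\omega_1\ne0$, take $m=\lceil\pi/(2|\omega_1|)\rceil$. Then $m|\omega_1|\in[\pi/2,3\pi/2]$, so $|1-\zeta^m|\ge1$. Thus $\lambda^{2m}\le\frac12$, and $1-\lambda\ge1/(4m)\ge|\omega_1|/6\pi$. ∎

**Theorem 4.3.** *Let $\mu$ be ergodic, $\beta>0$, and $f$ a real gauge-invariant observable. Let $f_r$ be the average of $\tau_xf$ over $x\in\{0,\dots,r-1\}^D$. Then*
$$(\operatorname{sd}f)^2\le\frac C\beta\sum_{r=1,2,4,8,\dots}r\,(\operatorname{Lip}f_r)^2 .$$

*Proof.* We may assume $\mathbb Ef=0$. By (4.1), it suffices to bound the total mass of $\rho=\rho_{\bar f}$.

On $|\omega|_\infty\le\pi/r$, the Fourier transform of the uniform distribution on $\{0,\dots,r-1\}^D$ has modulus at least $(2/\pi)^D$. So Lemma 4.1, applied to $f_r$, gives
$$\int_{|\omega|_\infty\le\pi/r}(1-\lambda)\,d\rho\le C(\operatorname{Lip}f_r)^2/\beta .$$
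By Lemma 4.2, $1-\lambda\ge1/(12r)$ on the shell $\pi/(2r)<|\omega|_\infty\le\pi/r$. Summing over shells gives the required bound for $\rho(\omega\neq0)$.

Since $\operatorname{Lip}f_r\to0$, the display also shows that $\rho(\omega=0,\lambda<1)=0$. The atom at $(1,0)$ vanishes by the mean ergodic theorem. ∎

For two inputs $y,y'$, write $\delta f=f(y)-f(y')$. Let $|\delta y|_Q$ be the Euclidean norm of $y-y'$ on the edges of $Q$. If $f$ is as in the theorem and the $Q_i$ are cubes of side $\ell_i\ge1$, then
$$|\delta f|\le\sum_ia_i|\delta y|_{Q_i}\ \text{ for all }y,y'\quad\Longrightarrow\quad\operatorname{sd}f\le C\beta^{-1/2}\sum_ia_i\sqrt{\ell_i}.\tag{4.2}$$
Indeed, Cauchy–Schwarz gives $\operatorname{Lip}f_r\le\sum_ia_i\min\{1,(2\ell_i/r)^{D/2}\}$. Now use Minkowski's inequality and $D\ge2$.

We have two ways to turn concentration into smallness. The first is elementary:
$$\mathbb P(f(Y)=0)\ge\tfrac12\quad\Longrightarrow\quad\|f\|_2\le\sqrt2\,\operatorname{sd}f.\tag{4.3}$$
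The second is the following lemma.

**Lemma 4.4.** *Let $\theta$ be the reflection in a mirror $x_i=r$, with $i\ge1$. Let $A$ be an $N\times N$ matrix-valued observable supported on one side, and put $\Delta=|A-\theta A|$. Then $\|\Delta\|_2\le C\operatorname{sd}\Delta$.*

*Proof.* The law of $Y$ is $\theta$-invariant. It is also reflection positive: condition on the noise in the mirror, average over the remaining noise, and use Proposition 3.2(a).

We may assume that $\varepsilon=\frac12\mathbb E\Delta$ is positive. Partition the space of matrices into congruent cubical cells of diameter $\varepsilon$. Let $p_{ab}$ be the probability that $A$ lies in cell $a$ and $\theta A$ in cell $b$. The matrix $(p_{ab})$ is symmetric and positive semidefinite, so $p_{ab}\le(p_{aa}+p_{bb})/2$. Each cell is within distance $4\varepsilon$ of at most $C$ cells. The inequalities of Markov and Chebyshev now give
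$$\tfrac12\le\mathbb P(\Delta\le4\varepsilon)\le C\sum_ap_{aa}\le C\,\mathbb P(\Delta\le\varepsilon)\le C(\operatorname{sd}\Delta)^2/\varepsilon^2 .$$
Hence $\mathbb E\Delta\le C\operatorname{sd}\Delta$. ∎

If $A$ is a transporter between two sites of the mirror, then $\Delta$ is gauge invariant, so Theorem 4.3 bounds $\operatorname{sd}\Delta$.

The last lemma of this section reduces Wilson loop bounds to the construction of one good transporter.

**Lemma 4.5.** *Let the observable $M$ be a transporter from $0$ to $Re_1$, supported in $0\le x_1\le R$. Put $\eta=N(\operatorname{Lip}M)^2/\beta$. If $\eta\le0.01$ and $\mathbb E|M|^2\ge0.99N$, then $W(R,R)\ge\frac12e^{-8\eta R}$.*

*Proof.* Let $c(t)=N^{-1}\mathbb E\langle\bar M(X_0),\bar M(X_t)\rangle$. Apply (4.1) and Lemma 4.1 to the $2N^2$ real coordinates of $M$. They give $c(0)\ge0.97$ and $c(0)-c(1)\le\eta$. By (3.2) and Jensen's inequality,
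$$c(R)\ge c(0)\bigl(c(1)/c(0)\bigr)^R\ge0.97\,e^{-2\eta R}.$$
It remains to prove that $W(R,R)\ge c(R)^4$.

Suppose $F,F'$ are contraction-valued and lie on opposite sides of a mirror with reflection $\theta$. Reflection positivity and Cauchy–Schwarz give
$$\bigl(N^{-1}\mu\langle F,F'\rangle\bigr)^2\le N^{-1}\mu\langle F,\theta F\rangle.\tag{4.4}$$
Number the corners $0$, $Re_1$, $Re_0+Re_1$, $Re_0$ as $0,1,2,3$. Let $h_{ij}$ be the straight holonomy from corner $i$ to corner $j$. Then
$$c(R)=N^{-1}\mu\bigl\langle\bar Mh_{12},\ h_{03}\,\tau_{Re_0}\bar M\bigr\rangle .$$
The two entries lie on opposite sides of $x_0=x_1$. With $\theta$ the reflection in that mirror, (4.4) gives
$$c(R)^2\le N^{-1}\mu\bigl\langle\bar Mh_{12},(\theta\bar M)h_{32}\bigr\rangle=N^{-1}\mu\bigl\langle h_{12}h_{23},\ \bar M^*\,\theta\bar M\bigr\rangle .$$
The last two entries lie on opposite sides of $x_0+x_1=R$. A second use of (4.4) gives $c(R)^4\le N^{-1}\mu\langle h_{12}h_{23},h_{10}h_{03}\rangle=W(R,R)$. ∎

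Lower bounds on $W(R,T)$ pass to mixtures. So in Sections 5 and 7 we assume that $\mu$ is ergodic.

## 5. The perimeter law

Fix an integer $K\ge2$ and put $\ell_j=K^j$. Until $K$ is chosen in §5.4, constants do not depend on it. A *$j$-cube* is the set of lattice points of $\ell_j(a+[0,1]^D)$, with $a\in\mathbb Z^D$. Two $j$-cubes are *adjacent* if they share a $(D-1)$-dimensional face.

### 5.1 Construction

To each $j$-cube $Q$ we attach three objects:

- a Hilbert space $\mathcal H_Q$, which is a direct sum of copies of $\mathbb C^N$, each located at a site of $Q$, so that gauge transformations act on it unitarily;
- an operator $P_Q$ on $\mathcal H_Q$, with $0\le P_Q\le1$;
- for each boundary site $x\in\partial Q$, a contraction $\phi_Q(x)$ from the copy of $\mathbb C^N$ at $x$ into $\mathcal H_Q$.

Both $P_Q$ and $\phi_Q(x)$ are gauge-covariant observables supported in $Q$. The aim is that $P_Q$ is usually a projection of rank $N$, and that $\phi_Q(x)$ is nearly an isometry onto its range. That range then plays the role of a single colour space for the whole cube.

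We define the objects for $Q=[0,\ell_j]^D$. We carry them to the other $j$-cubes by the group generated by the reflections in the mirrors $x_i\in\ell_j\mathbb Z$, $i\ge1$. This group acts simply transitively on $j$-cubes. So if $\theta$ is the reflection in the common face of adjacent cubes $q,q'$, then
$$\theta\bigl[\phi_q(z')^*\phi_q(z)\bigr]=\phi_{q'}(z')^*\phi_{q'}(z)\qquad(z,z'\in q\cap q').\tag{5.1}$$

For $j=0$, let $\mathcal H_Q$ be the copy of $\mathbb C^N$ at the origin, and let $P_Q=I$. Let $\phi_Q(x)$ be the ordered product of the $\Pi(y(e))$ along a fixed shortest path from $0$ to $x$.

Suppose level $j$ is defined. For adjacent $j$-cubes, and for a *chain* $\gamma=(q_0,\dots,q_r)$ of successively adjacent $j$-cubes, put
$$L_{qq'}=\operatorname*{avg}_{z\in q\cap q'}\phi_q(z)\phi_{q'}(z)^*,\qquad L_\gamma=P_{q_0}L_{q_0q_1}\cdots L_{q_{r-1}q_r}.$$

Let $Q=[0,\ell_{j+1}]^D$. Its boundary is covered by $n=2DK^{D-1}$ faces $\alpha$ of $j$-cubes. Let $q_\alpha\subset Q$ be the $j$-cube with face $\alpha$. For a $j$-cube $q\subset Q$, let $\gamma(\alpha,q)$ be the shortest chain from $q_\alpha$ to $q$ that first moves normally to $\alpha$, and then in the other directions in increasing order.

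Choose $(\alpha,q)$ uniformly at random. While the chain moves in a given direction, its other $D-1$ coordinates are independent and uniform. Therefore
$$\text{a given adjacent pair occurs in }\gamma(\alpha,q)\text{ with probability at most }K^{1-D}.\tag{5.2}$$

Put $\mathcal H_Q=\bigoplus_\alpha\mathcal H_{q_\alpha}$, with inclusions $\iota_\alpha$. Define a contraction $B:\bigoplus_{q\subset Q}\mathcal H_q\to\mathcal H_Q$ by its blocks
$$B_{\alpha q}=(nK^D)^{-1/2}L_{\gamma(\alpha,q)} .$$
Let $\chi$ equal $0$ below $\frac14$ and $1$ above $\frac34$, and be linear in between. For each $x\in\partial Q$, fix a face $\alpha$ containing $x$. Define
$$P_Q=\chi(BB^*),\qquad Z_\alpha=\sqrt n\,P_Q\iota_\alpha,\qquad T_\alpha=\Pi(2Z_\alpha),\qquad\phi_Q(x)=T_\alpha\,\phi_{q_\alpha}(x).$$

For self-adjoint $A,A'$ we have $|\chi(A)-\chi(A')|\le2|A-A'|$. To see this, take matrix elements between eigenbases of $A$ and $A'$.

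### 5.2 Deterministic Lipschitz bounds

**Lemma 5.1.** *There is $C_1\ge1$ with the following property. Put $\kappa_j=C_1^{\,j+1}\ell_j^{1-D/2}$. For every $j$-cube $Q$ and all inputs $y,y'$,*
$$|\delta P_Q|^2+\ell_j^{1-D}\sum_{x\in\partial Q}|\delta\phi_Q(x)|^2\le\kappa_j^2\,|\delta y|_Q^2 .$$

*Proof.* The case $j=0$ is clear. Assume the bound at level $j$. A face has at least $\ell_j^{D-1}$ sites, so
$$|\delta L_{qq'}|\le\kappa_j\bigl(|\delta y|_q+|\delta y|_{q'}\bigr).\tag{5.3}$$

Let $Q=[0,\ell_{j+1}]^D$. The chains $\gamma(\alpha,q)$ have length at most $DK$, and each edge lies in at most $2^D$ of the $j$-cubes. By Cauchy–Schwarz and (5.2),
$$|\delta B|^2=\operatorname*{avg}_{\alpha,q}|\delta L_{\gamma(\alpha,q)}|^2\le\frac2n\sum_\alpha|\delta P_{q_\alpha}|^2+2DK^{2-D}\sum_{q\sim q'}|\delta L_{qq'}|^2\le CK^{2-D}\kappa_j^2|\delta y|_Q^2 ,$$
where the second sum is over adjacent pairs in $Q$.

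Next, $|\delta P_Q|\le4|\delta B|$ and $\sum_\alpha|\delta T_\alpha|^2\le4n|\delta P_Q|^2$. Each face $\alpha$ has at most $(2\ell_j)^{D-1}$ sites. So
$$\sum_{x\in\partial Q}|\delta\phi_Q(x)|^2\le C\ell_{j+1}^{D-1}|\delta P_Q|^2+C\ell_j^{D-1}\kappa_j^2|\delta y|_Q^2 .$$
The quantity in the lemma at level $j+1$ is therefore at most $CK^{2-D}\kappa_j^2|\delta y|_Q^2$. Take $C_1^2\ge C$. ∎

Put $a_j=2\sqrt n\,\kappa_j$. At level $j+1$, each of $T_\alpha$, $P_Q$ and $P_{q_\alpha}$ is $a_{j+1}$-Lipschitz. Let $x$ be a boundary site of a $j$-cube $Q$. Unwinding the definition gives $i$-cubes $Q_i$, for $0\le i\le j$, such that
$$|\delta\phi_Q(x)|\le\sum_{i\le j}a_i|\delta y|_{Q_i}.\tag{5.4}$$
In view of (4.2), the size of the fluctuations is
$$s_j:=\beta^{-1/2}\sum_{i\le j}a_i\sqrt{\ell_i}=2\sqrt{n/\beta}\ \sum_{i\le j}C_1^{\,i+1}K^{i(4-d)/2}.\tag{5.5}$$
This is where the critical dimension four appears.

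### 5.3 The induction

Let $C_2\ge1$ be a constant, fixed below. Consider the following statement.

**(H$_j$)** For every $j$-cube $Q$, the operator $P_Q$ is a projection of rank $N$ with probability at least $0.9$. Moreover, $\|\phi_Q(x)\phi_Q(x)^*-P_Q\|_2\le C_2s_j$ for all $x\in\partial Q$.

Write $A\approx A'$ if $\|A-A'\|_2\le CC_2s_j$, where $C$ does not depend on $C_2$.

**Lemma 5.2.** *Assume* (H$_j$). *The following hold for $j$-cubes.*

*(i) $\phi_q(x)^*\phi_q(x)\approx I$ and $\phi_q(x)\phi_q(x)^*\phi_q(x')\approx\phi_q(x')$, for all $x,x'\in\partial q$.*

*(ii) $L_\gamma^*\approx L_{\gamma^{-1}}$, and $L_\gamma L_{\gamma'}\approx L_{\gamma\gamma'}$ whenever the chains can be concatenated.*

*(iii) If $\gamma,\gamma'$ have the same ends and length at most $r$, where $r\ge1$, then $\|L_\gamma-L_{\gamma'}\|_2\le CC_2r^2s_j$.*

*(iv) If such a chain $\gamma$ ends at $q$, then $V=L_\gamma\phi_q(x)$ satisfies $\|V^*V-I\|_2\le CC_2r^2s_j$.*

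*Proof.* The distance from $P_q$ to the set of rank $N$ projections is gauge invariant and $\kappa_j$-Lipschitz. It vanishes with probability at least $0.9$. By (4.2) and (4.3), its $L^2$ norm is at most $Cs_j$. So $P_q^2\approx P_q$, and $\phi_q(x)\phi_q(x)^*$ is close to a rank $N$ projection in the sense of $\approx$.

The distance between two Hermitian matrices bounds the $\ell^2$ distance between their ordered eigenvalues (the Hoffman–Wielandt inequality). Hence $\phi_q(x)^*\phi_q(x)\approx I$. Then
$$\phi_q(x)\phi_q(x)^*\phi_q(x')\approx P_q\phi_q(x')\approx\phi_q(x')\phi_q(x')^*\phi_q(x')\approx\phi_q(x'),$$
which proves (i).

Let $q,q'$ be adjacent and let $z,z'\in q\cap q'$. By (5.1), Lemma 4.4, (4.2) and (5.4),
$$\phi_q(z')^*\phi_q(z)\approx\phi_{q'}(z')^*\phi_{q'}(z).$$
Multiply by $\phi_q(z')$ on the left and by $\phi_{q'}(z)^*$ on the right. By (i), we get $\phi_q(z)\phi_{q'}(z)^*\approx\phi_q(z')\phi_{q'}(z')^*$. Averaging over $z'$ gives
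$$L_{qq'}\approx\phi_q(z)\phi_{q'}(z)^*\qquad\text{for every }z\in q\cap q'.$$
In particular, $P_qL_{qq'}\approx L_{qq'}\approx L_{qq'}P_{q'}$. This gives (ii).

If three consecutive cubes $q,q',q''$ of a chain share a site $z$, then
$$L_{qq'}L_{q'q''}\approx\phi_q(z)\phi_{q''}(z)^* .$$
The right side does not involve $q'$, and it is $\approx P_q$ when $q''=q$. So $L_\gamma$ is unchanged up to $\approx$ if we swap two consecutive perpendicular steps or delete a backtrack. At most $Cr^2$ such moves turn $\gamma$ into $\gamma'$. This proves (iii).

Finally, (iv) follows from (i)–(iii) by comparing $\gamma^{-1}\gamma$ with the trivial chain. ∎

**Lemma 5.3.** *There are constants $C_2$ and $c_0>0$ such that* (H$_j$) *holds whenever $K^ds_j\le c_0$.*

*Proof.* At level $0$, $\phi_Q(x)$ differs from a unitary holonomy by at most the sum of the $|\xi(e)|$ along the path. So (H$_0$) holds if $C_2$ is large.

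Assume (H$_j$) and $K^ds_j\le c_0$. We prove (H$_{j+1}$), which suffices because $s_j$ is increasing. By reflection invariance we may take $Q=[0,\ell_{j+1}]^D$. Write $A\simeq A'$ if $\|A-A'\|_2\le CC_2K^2s_j$.

*Step 1: $B$ is nearly a partial isometry of rank $N$.* Let $o=[0,\ell_j]^D$. For each $j$-cube $q\subset Q$, choose a shortest chain $\gamma_q$ from $q$ to $o$, and put $V_q=L_{\gamma_q}\phi_o(0)$. By (H$_j$) and Lemma 5.2,
$$V_q^*V_q\simeq I,\qquad L_{\gamma(\alpha,q)}\simeq V_{q_\alpha}V_q^* .$$
Form the column contractions $V=n^{-1/2}(V_{q_\alpha})_\alpha$ and $V'=K^{-D/2}(V_q)_q$. Then $B\simeq VV'^*$ and $V^*V\simeq I\simeq V'^*V'$.

Let $\hat V:\mathbb C^N\to\mathcal H_Q$ be an isometry from a polar decomposition of $V$. Then $|\hat V-V|\le|I-V^*V|$. Consequently
$$BB^*\simeq\hat V\hat V^*,\qquad P_Q\simeq\chi(\hat V\hat V^*)=\hat V\hat V^*\simeq\hat VV^* .$$
Since $\sqrt n\,V^*\iota_\alpha=V_{q_\alpha}^*$, it follows that
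$$\|Z_\alpha V_{q_\alpha}-\hat V\|_2\le CC_2\sqrt n\,K^2s_j\le CC_2K^ds_j .$$

*Step 2: the rounding is usually exact.* Fix $\alpha$. If $c_0$ is small in terms of $C_2$, then with probability at least $0.9$,
$$|BB^*-\hat V\hat V^*|\le\tfrac14\qquad\text{and}\qquad|Z_\alpha V_{q_\alpha}-\hat V|\le\tfrac12 .$$
The first inequality makes $P_Q$ a projection of rank $N$. This proves the first half of (H$_{j+1}$). The second shows that $Z_\alpha$ has $N$ singular values that are at least $\frac12$.

With probability at least $0.8$, these inequalities hold and $P_{q_\alpha}$ is also a projection of rank $N$. The range of $P_Q$ lies in the range of $B$, and the range of $\iota_\alpha^*B$ lies in that of $P_{q_\alpha}$. So on this event $Z_\alpha=P_QZ_\alpha P_{q_\alpha}$. Hence $T_\alpha$ maps the range of $P_{q_\alpha}$ isometrically onto the range of $P_Q$. That is, the observable
$$f_\alpha=|T_\alpha P_{q_\alpha}T_\alpha^*-P_Q|$$
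vanishes on this event.

*Step 3: the errors add.* The observable $f_\alpha$ is gauge invariant, supported in $Q$, and $4a_{j+1}$-Lipschitz. By (4.2) and (4.3),
$$\|f_\alpha\|_2\le C_3(s_{j+1}-s_j),$$
where $C_3$ does not depend on $C_2$. Since $T_\alpha$ is a contraction,
$$|\phi_Q(x)\phi_Q(x)^*-P_Q|\le|\phi_{q_\alpha}(x)\phi_{q_\alpha}(x)^*-P_{q_\alpha}|+f_\alpha .$$
Choose first $C_2\ge C_3$ and then $c_0$. This gives (H$_{j+1}$). ∎

### 5.4 Conclusion

Suppose $K^ds_j\le c_0$. Let $Q=[0,\ell_j]^D$ and $M=\phi_Q(0)^*\phi_Q(\ell_je_1)$. This is a transporter supported in $Q$. Lemma 5.2(i) gives $M^*M\approx I$. By (5.4), $\operatorname{Lip}M\le2\sum_{i\le j}a_i\le2\sqrt\beta\,s_j$. After decreasing $c_0$, Lemma 4.5 applies and gives
$$W(\ell_j,\ell_j)\ge\frac12\exp\Bigl(-\frac{32N}\beta\Bigl(\sum_{i\le j}a_i\Bigr)^2\ell_j\Bigr)\qquad\text{whenever }K^ds_j\le c_0.\tag{5.6}$$

**Proof of Theorem 1.** Take $K=\lceil4C_1^2\rceil$. Since $d\ge5$, we have $C_1K^{(4-d)/2}\le\frac12$. By (5.5), $s_j\le C\beta^{-1/2}$ for all $j$, and $\sum_ia_i\le C$. So for large $\beta$, (5.6) holds at every scale:
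$$W(\ell_j,\ell_j)\ge\tfrac12e^{-C\ell_j/\beta}.$$
Given $R,T$, choose $j$ with $\max(R,T)\le\ell_j\le K\max(R,T)$. By monotonicity, $W(R,T)\ge W(\ell_j,\ell_j)$. ∎

**Proof of Theorem 3 for $d=3$.** Put $b=\sqrt{\log\beta}$ and $K=\lceil e^b\rceil$. If $\ell_j\le\beta$, then $j\le b$. In that range, $\sum_{i\le j}a_i\le e^{Cb}$ and $K^3s_j\le e^{Cb}\sqrt{\ell_j/\beta}$. So (5.6) applies to some $j$ with $\beta e^{-Cb}\le\ell_j\le\beta$. By (3.3),
$$\sigma\le\ell_j^{-2}\log2+e^{Cb}/(\beta\ell_j)\le\beta^{-2}e^{Cb}.\qquad∎$$

## 6. Proof of Theorem 2

We show that the flux through a large ring fluctuates much more than it changes in one time step.

Keep $K=\lceil4C_1^2\rceil$ and put $\ell=\ell_j$. Consider the ring of eight $j$-cubes that surround $[0,\ell]^D$ in directions $1$ and $2$. Let $\gamma,\gamma'$ be its two halves, running from one corner cube to the opposite one. Put
$$F=\operatorname{tr}(L_\gamma L_{\gamma'}^*).$$
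This observable is gauge invariant. Since $|L_{qq'}|\le\sqrt N$, Lemma 5.1 and (5.3) give $\operatorname{Lip}F\le C\kappa_j$. Also
$$2\operatorname{Re}F=|L_\gamma|^2+|L_{\gamma'}|^2-|L_\gamma-L_{\gamma'}|^2 .$$
By Lemma 5.2(iii) and (iv), $\mathbb E\operatorname{Re}F\ge\frac12$ for large $\beta$, uniformly in $j$. This inequality passes to mixtures, and the rest of the proof does not use ergodicity.

Rescale the ring by $1/\ell$. Fix a smooth compactly supported real $1$-form on $\mathbb R^d$ that is closed near the rescaled ring and has circulation $1$ around it. Let $\eta(e)$ be its integral over the rescaled edge $e/\ell$. The sum $\eta(p)$ around a plaquette is $O(\ell^{-2})$, and it vanishes for all but $C\ell^d$ plaquettes. So $\sum_p\eta(p)^2\le C\ell^{d-4}$.

Multiply each edge variable by $e^{it\eta(e)}$. On each cube of the ring this is a gauge transformation by scalars. On the common face of two adjacent cubes, the two gauge transformations differ by a constant phase. The product of these phases around the ring is $e^{\pm it}$. So $F$ is multiplied by $e^{\pm it}$, and so is $\bar F$.

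Let $\partial$ be the derivative in $t$ at $0$, let $S=\beta\sum_p\operatorname{Re}\operatorname{tr}(I-U_p)$, and put $f=\operatorname{Im}\bar F$. Only finitely many terms contribute to $\partial S$. The Gibbs equations give $\mu(\partial g)=\mu(g\,\partial S)$ for smooth local $g$. Taking $g=1$, $f$ and $\partial S$, we obtain
$$\tfrac14\le\mu(\partial f)^2\le\operatorname{Var}(f)\,\mu\bigl((\partial S)^2\bigr)=\operatorname{Var}(f)\,\mu(\partial^2S)\le C\beta\ell^{d-4}\operatorname{Var}f .$$

The spectral measure $\rho$ of $f-\mu(f)$ has mass $\operatorname{Var}f$. By Lemma 4.1,
$$\int(1-\lambda)\,d\rho\le C\kappa_j^2/\beta\le C\,C_1^{2j}\ell^{3-d}/\beta\le C\,4^{-j}\operatorname{Var}f .$$
For large $j$, Jensen's inequality gives $\operatorname{Cov}(f,\tau_{te_0}f)\ge(1-C4^{-j})^t\operatorname{Var}f$. Choose $j$ so that $1-C4^{-j}\ge e^{-m}$. ∎

## 7. Proof of Theorem 3 for $d=4$

In four dimensions we cannot afford to lose a constant factor $C_1$ at each scale. We use a direct average over paths instead.

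Let $J=2^m$ be the largest power of two with $J\le c_1\beta^{1/6}$, where $c_1$ is a small constant. Take $\beta$ so large that $m\ge3$. We define transporters $M_j$ from $0$ to $2^je_1$, for $0\le j\le J$. Translating and permuting coordinates gives copies of $M_j$ for other steps of length $2^j$.

**Construction.** Let $M_0=\Pi(2y(0,e_1))$. For $j\ge1$, define a random route $\gamma$ from $0$ to the mirror $x_1=2^{j-1}$. It begins with a unit step in direction $1$. It continues with stages $i=0,\dots,j-2$, each of which consists of:

- a step of length $2^i$ in direction $1$;
- if $i\le j-m$, a step of length $2^i$ in direction $2$ and then one in direction $3$, each included independently with probability $\frac12$.

Let $H_\gamma$ be the ordered product of the corresponding copies of the $M_i$. With $\theta$ the reflection in the mirror, put
$$\tilde M_j=\operatorname*{avg}_\gamma H_\gamma(\theta H_\gamma)^*,\qquad M_j=\Pi\bigl((1+1/J)\tilde M_j\bigr).$$
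The transverse steps of stage $i$ occur at $x_1=2^{i+1}$, with $i\le j-3$. By induction, $H_\gamma$ is supported in $0\le x_1\le2^{j-1}$, and $M_j$ is supported in $[0,2^j]\times[-2^j,2^j]^2$.

**Lipschitz bounds.** Say that a nonnegative function $w$ on edges *dominates* $F$ if $|\delta F|\le\sum_ew(e)|\delta y(e)|$. Dominating functions add under products of contractions, and average under averages. So the construction yields functions $w_j$ that dominate $M_j$ and $\tilde M_j$. Their total masses satisfy $\|w_0\|_{\ell^1}=2$ and
$$\|w_j\|_{\ell^1}=2\Bigl(1+\frac1J\Bigr)\Bigl(\|w_0\|_{\ell^1}+\sum_{i\le j-2}\|w_i\|_{\ell^1}+\sum_{i\le j-m}\|w_i\|_{\ell^1}\Bigr).$$
Thus $\max_{i\le j}2^{-i}\|w_i\|_{\ell^1}$ grows by a factor of at most $(1+1/J)(1+4/J)$ per step. Hence $\|w_j\|_{\ell^1}\le C2^j$ for $j\le J$.

Let $u_r$ be the uniform distribution on $\{0,\dots,r-1\}^3$. Define a norm by
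$$[w]^2=\sum_{r=1,2,4,\dots}r\,\|w*u_r\|_{\ell^2}^2 .$$
It is invariant under lattice symmetries. By Theorem 4.3, a real gauge-invariant observable dominated by $w$ has variance at most $C[w]^2/\beta$.

At the start of stage $i$, the transverse position of the route is uniform on a square of side $b_i=2^{\min(i,(j-m+1)_+)}$. It is independent of the choices made in that stage. So the contribution of stage $i$ is a function of mass at most $C2^i$, convolved with the uniform distribution on this square. By Young's inequality, its convolution with $u_r$ has $\ell^2$ norm at most $C2^ir^{-1/2}/\max(r,b_i)$.

Since $\sum_i2^i/b_i\le2J$, summing over stages and their mirror images gives $\sqrt r\,\|w_j*u_r\|_{\ell^2}\le C\min(J,2^j/r)$. Therefore
$$[w_j]^2\le CJ^3\qquad(j\le J).\tag{7.1}$$

**Near-unitarity.** For a contraction $A$, put $v(A)=N-|A|^2\ge0$. Then $v(AB)\le v(A)+v(B)$. We prove by induction that
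$$\mathbb E\,v(M_j)\le C_4J^4/\beta .\tag{7.2}$$
For $j=0$ this holds because $M_0$ is unitary when $|\xi(0,e_1)|\le\frac12$.

For two routes, put $A=H_{\gamma'}^*H_\gamma$. This is a transporter between two sites of the mirror, and a product of at most $CJ$ earlier transporters. By Lemma 4.4 and (7.1), $\mathbb E|A-\theta A|^2\le CJ^5/\beta$. Since $|\tilde M_j|^2=\operatorname{avg}_{\gamma,\gamma'}\langle A,\theta A\rangle$,
$$\mathbb E\,v(\tilde M_j)=\operatorname*{avg}_{\gamma,\gamma'}\Bigl(\mathbb E\,v(A)+\tfrac12\mathbb E|A-\theta A|^2\Bigr)\le C(1+C_4)\frac{J^5}\beta\le\frac1{4J},$$
provided $c_1$ is small in terms of $C_4$.

Write $v=v(\tilde M_j)$. We always have $v(M_j)\le v$. If $v\le1/(2J)$, then $M_j$ is unitary. Otherwise $(v-\mathbb Ev)^2\ge v^2/4\ge v/(8J)$. Since $2\sqrt N\,w_j$ dominates $v$, it follows that
$$\mathbb E\,v(M_j)\le8J\operatorname{Var}v\le CJ^4/\beta .$$
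The last constant does not depend on $C_4$. So we may fix $C_4$ and then $c_1$, and (7.2) follows.

**Conclusion.** By (7.1), $(\operatorname{Lip}M_J)^2\le\|w_J\|_{\ell^2}^2\le CJ^3$. Together with (7.2), this shows that Lemma 4.5 applies to $M_J$ for large $\beta$, with $R=2^J$. Thus $W(R,R)\ge\frac12e^{-R}$. By (3.3), $\sigma\le2^{1-J}\le\exp(-c\beta^{1/6})$. ∎
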